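\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem 1A}
\newtheorem*{thmB}{Theorem 1B}
\newtheorem*{thmC}{Theorem 1C}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{eg}{Example}

\title[Multiplying Schubert classes on isotropic Grassmannians]{Multiplying Schubert classes on isotropic Grassmannians using tropical linear algebra}
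\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a positive rule for all Schubert structure constants of all symplectic and even orthogonal Grassmannians. Each constant is a sum of lattice indices over a finite set, which is read off from the minors of one explicit matrix. The same rule covers many products on the complete isotropic flag manifolds, including that of an arbitrary Schubert class with a class from a maximal isotropic Grassmannian. It extends the type $A$ weight formula of Hodges and Yin. The proof rests on an identity of logarithmic volume forms, valid for every triple intersection in every Lie type.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{From restriction to multiplication}

The Schubert classes of a flag manifold multiply as $\sigma_u\sigma_v=\sum_w c_{uv}^w\sigma_w$, where $c_{uv}^w$ is the number of flags in prescribed positions relative to three general flags. Halacheva, Knutson and Zinn-Justin \cite{HKZJ} found a positive rule for restricting a Schubert class from $Gr(k,2n)$ to the symplectic Grassmannian $SpGr(k,2n)$. Is there also one for multiplying two Schubert classes of $SpGr(k,2n)$?

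For $k=n$ the answer is classical, by Pragacz's identification of these classes with Schur $Q$-functions \cite{Pra} and the shifted Littlewood--Richardson rule \cite{Ste}. For $k<n$ there are Pieri rules \cite{PR,BKT} and a rule for $k=2$ \cite{SY}. On complete isotropic flag manifolds, Bergeron and Sottile \cite{BS} multiply by a one-row $Q$-function, and Wyser \cite{Wys} treats pairs of signed shuffles.

In type $A$ the general problem has recently been solved in several senses. Spink and Tewari \cite{ST} write $c_{uv}^w$ as a sum of squares with rational weights, using Kostant's harmonic forms (which exist in all types). Lam \cite{Lam} writes it as the rank of an explicit matrix. Hodges and Yin \cite{HY} write it as a sum of integer weights of ``labels'', which record the valuations of the solutions when the three flags are defined over a valued field. They go on to recognize labels in polynomial time.

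We prove a formula of this last kind for isotropic Grassmannians. Counting solutions by labels and lifting them from binomial systems are ideas of \cite{HY}. Their argument needs two facts: the incidence equations are linear in the entries of a triangular matrix, and the parameters of each solution have independent valuations. We prove the second fact in every Lie type, by a different method. The triangular symplectic matrices do not form a linear space, but we recover the first fact by changing coordinates and by choosing a suitable lift of the problem to complete flags.

\subsection{Multiplication on $SpGr(k,2n)$ and $OGr(k,2n)$}\label{ssec:rule}

Let $G=Sp_{2n}$ and $n'=n$, or $G=SO_{2n}$ and $n'=n-1$. In a hyperbolic basis $e_1,\dots,e_n,f_1,\dots,f_n$, the unipotent radical $U$ of a Borel subgroup $B$ consists of the matrices
\[
(Q,A):=\begin{pmatrix}1&Q\\0&1\end{pmatrix}\begin{pmatrix}A&0\\0&A^{-T}\end{pmatrix},
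\]
with $A$ upper unitriangular, and $Q$ symmetric (for $Sp_{2n}$) or skew (for $SO_{2n}$). Let $g_1,\dots,g_N$ list the free entries $A_{ac}$ and $Q_{ac}$ with $a\le c$. Give them $\Q$-linearly independent real weights $\omega_1,\dots,\omega_N$ with
\begin{equation}\label{eq:weights}
\bigl|\omega(Q_{ac})-(c-a)^2\bigr|<\tfrac1{2n},\qquad
\bigl|\omega(A_{ac})-(c-a)^2+n^3(c-a)\bigr|<\tfrac1{2n}.
\end{equation}
Put $g_0=1$, $\omega_0=0$, and $\Gamma=\sum_p\Z\omega_p$.

Let $u,v\le w$ in the Weyl group $W$, with $\ell(u)+\ell(v)=\ell(w)=:\ell$, and put $d=N-\ell$. The Marsh--Rietsch parametrizations, recalled in \S\ref{sec:setup}, describe general points $awB$ and $a'wB$ of the open Richardson varieties $R_{u,w}$ and $R_{v,w}$. Here $a,a'\in U\cap wU_-w^{-1}$, and their entries are Laurent polynomials in a total of $\ell$ parameters $q=(q_1,\dots,q_\ell)$. Write $a=(M,X)$ and $a'^{-1}=(M',X')$.

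The Lie algebra of $U\cap wUw^{-1}$ is $\fq\oplus\fa$, a sum of coordinate subspaces of $Q$-matrices and of strictly upper triangular matrices, of total dimension $d$. Consider the injective affine map
\begin{equation}\label{eq:affine}
\fq\oplus\fa\to U,\qquad
(\eta,\xi)\mapsto\Bigl(M+X\bigl(M'+\eta+\xi M'+M'\xi^T\bigr)X^T,\ X(1+\xi)X'\Bigr).
\end{equation}
Let $L(q)$ be its $(d+1)\times(N+1)$ matrix in homogeneous coordinates. Thus one row is $1$ followed by the coordinates of the image of $0$. Each other row is $0$ followed by the coordinates of the linear part applied to a basis vector. For a $(d+1)$-subset $J\subseteq\{0,\dots,N\}$, let $D_J(q)$ be the minor on the columns $J$.

For $b\in\R^\ell$ and a Laurent polynomial $D$, let $\val_b(D)$ be the least value of $m\cdot b$ over the monomials $q^m$ of $D$, with $\val_b(0)=\infty$.

\begin{defn}
A \textbf{label} of $(u,v,w)$ is a point $b\in\R^\ell$, with $\Q$-linearly independent coordinates, such that the sets $J$ minimizing
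\[
\val_b(D_J)-\sum_{p\in J}\omega_p
\]
cover $\{0,\dots,N\}$. Its \textbf{weight} $\wt(b)$ is the index of $\Gamma$ in $\Gamma+\Z b_1+\dots+\Z b_\ell$.
\end{defn}

Lemma \ref{lem:shape} shows that there are finitely many labels. Each is determined by a set partition of $\{0,\dots,N\}$ and an integer matrix $E$, and has weight $|\det E|$.

Regard $W$ as a group of signed permutations. Call $w$ \textbf{sorted} if the negative entries among $w(1),\dots,w(n')$ occur in increasing order of absolute value. Let $P$ be the stabilizer of $\langle e_1,\dots,e_k\rangle$, where $1\le k\le n$. Right multiplication by $W_P$ can permute the first $k$ entries and make $w(k+1),\dots,w(n')$ positive. So every coset $wW_P$ contains a sorted element.

\begin{thmA}
Let $\lambda,\mu\le\nu$ be minimal coset representatives, indexing Schubert classes of $G/P=SpGr(k,2n)$ or $OGr(k,2n)$, with $\ell(\lambda)+\ell(\mu)=\ell(\nu)$. Choose $z\in W_P$ so that $\nu z$ is sorted. Then
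\[
c_{\lambda\mu}^\nu=\sum_b\wt(b),
\]
summed over the labels of $(\lambda z,\mu,\nu z)$.
\end{thmA}

All other structure constants of $G/P$ vanish. Those of $OGr(k,2n+1)$ are the symplectic ones multiplied by $2^{s(\nu)-s(\lambda)-s(\mu)}$, where $s$ counts negative entries \cite{BS}.

\begin{eg}
On $SpGr(2,4)$ take $\lambda=\mu=s_2$, $\nu=s_1s_2$ and $z=1$. We use the reciprocals of the Marsh--Rietsch parameters, which only negates $b$. With columns $1,A_{12},Q_{11},Q_{12},Q_{22}$, of weights approximately $0,-7,0,1,0$,
\[
L(q)=\begin{pmatrix}1&q_1-q_2&0&0&0\\0&0&2q_1&1&0\\0&0&q_1^2&q_1&1\end{pmatrix}.
\]
Covering the last three columns forces $2b_1=\omega(Q_{11})-\omega(Q_{22})$. Covering the first two then forces $b_2=\omega(A_{12})$. There is one label, of weight $2$, as befits a quadric threefold.
\end{eg}

\subsection{Interlude: four triangles with one volume form}\label{ssec:interlude}

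Now let $G$ be any complex semisimple group, $N=\dim U$, and suppose $c_{uv}^w>0$. Take the three reference flags
\[
F_1=w_0B,\qquad F_2=gw_0B,\qquad F_3=B\qquad(g\in U).
\]
Let $v_\rho$ be a highest weight vector of weight $\rho$, and $\Delta(g)$ the coefficient of $v_\rho$ in $g\dot w_0v_\rho$. The three flags are pairwise opposite exactly when $\Delta(g)\ne0$. Put
\[
Y=\{(g,F):\ g\in U,\ \Delta(g)\neq0,\ F\in R_{u,w},\ g^{-1}F\in R_{v,w}\}.
\]
The projection $\varphi:Y\to U$ has degree $c_{uv}^w$.

The four flags $F,F_1,F_2,F_3$ are the vertices of a tetrahedron. The face $(F_1,F_2,F_3)$ carries the form $\Omega=dg/\Delta(g)$, where $dg$ is a Haar form. Each of the other three faces determines a point of a Richardson variety (see \S\ref{sec:setup}). Together these points have $N$ Marsh--Rietsch parameters $t_1,\dots,t_N$, which include $q_1,\dots,q_\ell$.

\begin{thm}\label{thm:volume}
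There is a constant $\kappa\ne0$ such that
$\varphi^*\Omega=\kappa\,\dlog t_1\wedge\dots\wedge\dlog t_N$.
\end{thm}

It follows that, for suitable $g$ over a valued field, the parameters of \emph{every} solution $F$ have linearly independent valuations (Corollary \ref{cor:indep}). In type $A$, Hodges and Yin \cite[\S4]{HY} prove the independence for $q_1,\dots,q_\ell$ by a tensor rank argument.

\begin{eg}
For $Sp_4$, $u=v=s_1$ and $w=s_2s_1$, again with reciprocal parameters, $Y$ is given by $Q_{12}=-A_{12}q_2$ and $Q_{22}=q_1-q_2$. Here $\Delta=\Delta_1\Delta_2$, with $\Delta_1=Q_{11}-A_{12}Q_{12}$ and $\Delta_2=\det Q$. One computes
\[
\varphi^*\Omega=\pm\tfrac12\,\dlog q_1\wedge\dlog q_2\wedge\dlog\Delta_1\wedge\dlog\Delta_2 .
\]
\end{eg}

\subsection{Multiplication on complete isotropic flag manifolds}

\begin{thmB}
Let $G=Sp_{2n}$ or $SO_{2n}$, and let $u,v\le w$ with $\ell(u)+\ell(v)=\ell(w)$. If $w$ is sorted, then in $H^*(G/B)$ the constant $c_{uv}^w$ is the sum of the weights of the labels of $(u,v,w)$.
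\end{thmB}

No further condition is placed on $u$ or $v$. Since $c_{uv}^w=\int\sigma_u\sigma_v\sigma_{w_0w}$, this computes every triple product in which \emph{one} factor $\sigma_x$ has $w_0x$ sorted. For instance, suppose $\sigma_x$ is pulled back from a maximal isotropic Grassmannian. Then $w_0x$ has descents at $1,\dots,n'-1$, so it is sorted. Theorem 1B therefore multiplies an arbitrary Schubert class by an arbitrary Schur $Q$- or $P$-class. Unsigned permutations are sorted too, so the type $A$ constants are included.

The result falls short of \cite{HY} in two ways. We do not treat all triples on $G/B$. Also, testing a label requires the lowest terms of minors of $L(q)$, and we do not prove that this can be done in polynomial time. We therefore make no claim of membership in $\#\mathrm P$.

To prove Theorem \ref{thm:volume} we map $Y$ once to its outer face and once to its three inner faces. The two maps turn out to have the same Jacobian, namely the transversality determinant used in \cite{BK,Pur}.

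\section{The groups, Richardson varieties, and configuration spaces}\label{sec:setup}

In \S\S\ref{sec:setup}--\ref{sec:log} we take $G$ simply connected, which changes neither $G/B$ nor $U$. Fix opposite Borel subgroups $B,B_-$ with unipotent radicals $U,U_-$, simple root subgroups $x_i(z)\in U$ and $y_i(z)\in U_-$, and lifts $\dot w$ of the elements of $W$. The class $\sigma_u$ is that of $\overline{B_-uB}/B$.

For $u\le w$ let $R_{u,w}=(B_-uB/B)\cap(BwB/B)$. Fix a reduced word for $w$, and in it the rightmost reduced subword for $u$. Replace each letter $i$ of the subword by $\dot s_i$, and each other letter $i$ by $y_i(t)$, with a new parameter $t$ each time. Multiplying and projecting to $G/B$ gives an isomorphism from $(\C^*)^{\ell(w)-\ell(u)}$ onto a dense open subset of $R_{u,w}$ \cite[Proposition 5.2]{MR}.

As in \cite{FG}, a \textbf{decorated flag} is a point $\widehat F=hU$ of $G/U$. A flag $E$ has \textbf{position} $x\in W$ from $\widehat F$ if $E=h\gamma\dot xB$ for some $\gamma\in U$. It then inherits the decoration $\widehat E=h\gamma\dot xU$. This is well defined because $U\cap\dot xB\dot x^{-1}=U\cap\dot xU\dot x^{-1}$. For fixed underlying flags, $\widehat F\mapsto\widehat E$ is a bijection between their decorations.

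Fix $u,v\le w$ with $\ell(u)+\ell(v)=\ell(w)$. Put
\[
w_1=u^{-1}w_0,\quad w_2=v^{-1}w_0,\quad w_3=w^{-1},\qquad
S_i=U\cap\dot w_iU\dot w_i^{-1},\quad S=S_1\times S_2\times S_3 .
\]
The groups $S_i$ have dimensions $\ell(u)$, $\ell(v)$ and $N-\ell(w)$, so $\dim S=N$. Let $\mathcal P$ be the variety of tuples $(\widehat F,F_1,F_2,F_3)$ in which $F_i$ has position $w_i$ from $\widehat F$. It is the quotient of $G\times U^3$ by a free action of $U\times S$, via
\begin{equation}\label{eq:P}
(h,u_1,u_2,u_3)\mapsto(hU,\ hu_1\dot w_1B,\ hu_2\dot w_2B,\ hu_3\dot w_3B).
\end{equation}
In particular it is smooth and irreducible. Let $\mathcal P^\circ$ be the open subset where the $F_i$ are pairwise opposite.

The group $G$ acts simply transitively on pairs consisting of a decorated flag and an opposite flag. Normalizing $(\widehat F_3,F_1)=(U,w_0B)$ identifies $\mathcal P^\circ/G$ with the variety $Y$ of \S\ref{ssec:interlude}. By Kleiman's theorem \cite{Kle}, the general fiber of $\varphi$ consists of $c_{uv}^w$ reduced points.

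Similarly, let $\mathcal M_{ij}$ be the quotient by $G$ of the variety of triples $(\widehat F,F_i,F_j)$ with the same positions and with $F_i,F_j$ opposite. Normalizing one decorated flag to $U$ and the other flag to $w_0B$ gives
\[
\mathcal M_{31}\cong R_{u,w},\qquad \mathcal M_{23}\cong R_{v,w},\qquad \mathcal M_{12}\cong R_{v,w_0u}.
\]
Here we normalize $\widehat F_3$ in the first two cases and $\widehat F_1$ in the third. The dimensions add up to $N$. Forgetting one $F_i$ at a time defines
\[
\psi:Y\to\mathcal M:=\mathcal M_{12}\times\mathcal M_{23}\times\mathcal M_{31}.
\]
Its last two components send $(g,F)$ to $g^{-1}F$ and $F$. The functions $t_1,\dots,t_N$ are the Marsh--Rietsch coordinates of $\mathcal M$, pulled back by $\psi$. We will see that $\psi$ is dominant when $c_{uv}^w>0$, so this makes sense.

\section{Volume forms and their Jacobians}\label{sec:jac}

A \textbf{volume form} is a nowhere vanishing regular form of top degree. We write $\doteq$ for equality up to a nonzero constant factor.

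Suppose a unimodular group $H$ acts freely on a smooth variety, with smooth quotient, and preserves a volume form. Contracting with a fixed generator of $\bigwedge^{\rm top}\operatorname{Lie}H$ gives a volume form on the quotient. An equivariant map between two such varieties has the same Jacobian as the induced map of quotients. All groups we divide by are products of semisimple and unipotent groups, hence unimodular.

Starting from Haar forms in \eqref{eq:P}, we obtain volume forms on $\mathcal P$ and $Y$, and in the same way on each $\mathcal M_{ij}$. Call the resulting forms $\mu_{\mathcal P}$, $\mu_Y$ and $\mu_{\mathcal M}$. Using fixed bases of $\fs_i=\operatorname{Lie}S_i$ and $\fu=\operatorname{Lie}U$, define
\[
\mathcal J(u_1,u_2,u_3)=\det\Bigl(\fs_1\oplus\fs_2\oplus\fs_3\to\fu,\quad(\xi_i)\mapsto\textstyle\sum_i\Ad(u_i)\xi_i\Bigr).
\]
This is invariant under $U\times S$, so it is a regular function on $Y$.

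\begin{prop}\label{prop:psi}
$\psi^*\mu_{\mathcal M}\doteq\mathcal J\,\mu_Y$.
\end{prop}

\begin{proof}
We work throughout on the open sets where the $F_i$ are pairwise opposite. Divide $G\times U^3$ by $G\times U$ first, using the invariants
\[
a_1=u_1^{-1}u_2,\qquad a_2=u_2^{-1}u_3,\qquad a_3=u_3^{-1}u_1 .
\]
Let $S\times S$ act on $U^3$ by
\[
(s,s')\cdot a=(s_1a_1s_2'^{-1},\ s_2a_2s_3'^{-1},\ s_3a_3s_1'^{-1}).
\]
Then $\mathcal M$ is the quotient of $U^3$ by $S\times S$, while $Y$ is the quotient of $Z=\{a_1a_2a_3=1\}$ by the diagonal copy of $S$. So $\psi$ is the quotient by $S\times S$ of the map
\[
(S\times S)\times^SZ\cong S\times Z\longrightarrow U^3,\qquad(s,a)\mapsto(s_1a_1,s_2a_2,s_3a_3),
\]
where $S$, $Z\cong U^2$ and $U^3$ carry Haar forms. By equivariance we may compute its Jacobian at $s=1$.

On the target use the coordinates $(a_1,a_2,a_1a_2a_3)$. This change preserves the Haar form and makes the Jacobian matrix block triangular. One diagonal block is the identity of the tangent space of $Z$. The other is
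\[
(\xi_i)\mapsto\xi_1+\Ad(a_1)\xi_2+\Ad(a_1a_2)\xi_3=\Ad(u_1)^{-1}\sum_i\Ad(u_i)\xi_i ,
\]
which has determinant $\mathcal J$.
\end{proof}

\begin{prop}\label{prop:phi}
There is an invertible regular function $f$ on $\mathcal M$ with $\varphi^*\Omega=(\psi^*f)\,\mathcal J\,\mu_Y$.
\end{prop}

\begin{proof}
Consider the $G$-equivariant map
\[
\pi:\mathcal P\to G/B\times G/B\times G/U,\qquad(\widehat F,F_1,F_2,F_3)\mapsto(F_1,F_2,\widehat F_3).
\]
The space $G/U$ has an invariant volume form. A decoration $hU$ of a flag gives a volume element on $T_{hB}(G/B)$, by translating a fixed one on $\fg/\fb$. Hence $\widehat F_1$ and $\widehat F_2$ determine a volume element $\theta$ on the target at the image of each point of $\mathcal P$.

\emph{The Jacobian of $\pi$ with respect to $\mu_{\mathcal P}$ and $\theta$ is $\doteq\mathcal J$.} We may take $h=1$ in \eqref{eq:P}. Put $\fb_i=\Ad(u_i\dot w_i)\fb$ and $\fu_i=\Ad(u_i\dot w_i)\fu$. Then
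\[
\fu\cap\fb_i=\fu\cap\fu_i=\Ad(u_i)\fs_i,\qquad\fu+\fb_i=\fb+\fb_i .
\]
Each space below that carries an index $i$ is the image under $\Ad(u_i)$ of a fixed space, and we transport a fixed volume element to it. These choices agree with $\mu_{\mathcal P}$ and $\theta$ up to constants, since $\Ad(u_i)$ has determinant $1$ on $\fu$, $\fb$ and $\fg$.

The tangent space of $\mathcal P$ has the subspace $\bigoplus_i\fu/(\fu\cap\fu_i)$, with quotient $\fg/\fu$. The tangent space of the target is $\fg/\fb_1\oplus\fg/\fb_2\oplus\fg/\fu_3$. The differential of $\pi$ embeds the subspace summand by summand, with constant determinant onto its image. On the quotients it induces the diagonal map
\[
\fg/\fu\to\fg/(\fb+\fb_1)\oplus\fg/(\fb+\fb_2)\oplus\fg/(\fu+\fu_3).
\]
This maps $\fb/\fu$ isomorphically onto $(\fb+\fb_3)/(\fu+\fu_3)$, again with constant determinant. What remains is
\[
\fg/\fb\to\textstyle\bigoplus_i\fg/(\fb+\fb_i).
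\]
Its transpose under the Killing form is the sum map $\bigoplus_i(\fu\cap\fu_i)\to\fu$, whose determinant is $\mathcal J$.

\emph{Comparison with $dg$.} The open subset of the target where $F_1$ and $F_2$ are opposite to $F_3$ is isomorphic to $G\times U$, and $\varphi$ is the quotient of $\pi|_{\mathcal P^\circ}$ by $G$. The Haar form of $G\times U$ is, up to a constant, a product of three forms. One is the invariant form on $G/U$. The other two are Haar forms on the cell of flags opposite to $F_3$, normalized by $\widehat F_3$. Indeed, both sides are $G$-invariant, and they have constant ratio along $\{(w_0B,gw_0B,U)\}$.

So for $i=1,2$ we have two volume elements on $T_{F_i}(G/B)$, one from $\widehat F_i$ and one from $\widehat F_3$. Their ratio is a nowhere vanishing $G$-invariant function of $(\widehat F_3,\widehat F_i)$, hence a unit on $\mathcal M_{31}$ or $\mathcal M_{23}$. Thus $\varphi^*dg$ is $\mathcal J\mu_Y$ times a unit pulled back from $\mathcal M$.

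\emph{The denominator.} The irreducible representation of highest weight $\rho$ has a nondegenerate invariant bilinear form. Put $\delta(hU,h'U)=\langle hv_\rho,h'v_\rho\rangle$, which is nonzero exactly on opposite pairs. Then
\[
\Delta(g)\doteq\frac{\delta(\widehat F_1,\widehat F_2)}{\delta(\widehat F_3,\widehat F_1)\,\delta(\widehat F_3,\widehat F_2)} .
\]
To see this, note that the right side does not depend on the decorations of $F_1$ and $F_2$, and evaluate it on $(\dot w_0U,g\dot w_0U,U)$. Each of the three factors is a unit on one of the $\mathcal M_{ij}$.
\end{proof}

\section{Logarithmic forms as a test for independence}\label{sec:log}

Let $\K$ be the field of Hahn series $\sum_\gamma c_\gamma\tau^\gamma$, with $c_\gamma\in\C$ and well-ordered support in $\R$. It is algebraically closed and complete for the valuation $\val$ given by the least exponent. We call elements of $\K^*$ \textbf{independent} if their valuations are $\Q$-linearly independent. Distinct monomials in such elements have distinct valuations, so independent elements are algebraically independent over $\C$.

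The next lemma is an elementary form of the principle behind the skeleton of a volume form \cite{KS,MN}.

\begin{lem}\label{lem:dlog}
Let $K\subset\K$ be a finitely generated extension of $\C$ of transcendence degree $N$. Let $f_1,\dots,f_N\in K$ be independent, let $h_1,\dots,h_N\in K^*$, and write
\[
\dlog h_1\wedge\dots\wedge\dlog h_N=r\,\dlog f_1\wedge\dots\wedge\dlog f_N,\qquad r\in K.
\]
Then $\val r\ge0$, with equality if and only if $h_1,\dots,h_N$ are independent.
\end{lem}

\begin{proof}
Choose $\Q$-linear maps $\chi_i:\R\to\Q$ dual to the numbers $\val f_j$. Since $K$ has transcendence degree $N$, they are coordinates on the $\Q$-span of $\val(K^*)$. The formula $\partial_i\sum c_\gamma\tau^\gamma=\sum\chi_i(\gamma)c_\gamma\tau^\gamma$ defines a $\C$-derivation of $\K$. For $h\neq0$, the series $\partial_ih/h$ is $\chi_i(\val h)$ plus terms of positive valuation. Evaluating both forms on $(\partial_1,\dots,\partial_N)$ shows that $r$ is $\det\bigl(\chi_i(\val h_j)\bigr)$ plus terms of positive valuation.
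\end{proof}

The following fact is known (see \cite[\S7]{Rie}). We include a short proof.

\begin{lem}\label{lem:Omega}
There are polynomials $h_1,\dots,h_N$ on $U$ with $\Omega\doteq\dlog h_1\wedge\dots\wedge\dlog h_N$.
\end{lem}

\begin{proof}
Take a reduced word $(i_1,\dots,i_N)$ for $w_0$, and put $\gamma_k=x_{i_1}(z_1)\dot s_{i_1}\cdots x_{i_k}(z_k)\dot s_{i_k}$. With $\dot w_0=\dot s_{i_1}\cdots\dot s_{i_N}$, the map $z\mapsto\gamma_N\dot w_0^{-1}$ is an isomorphism $\C^N\to U$. So $dg\doteq dz_1\wedge\dots\wedge dz_N$.

Let $h_k$ be the coefficient of $v_\rho$ in $\gamma_kv_\rho$, so that $h_0=1$ and $h_N=\Delta$. Since $\langle\rho,\alpha_i^\vee\rangle=1$, we have $x_i(z)\dot s_iv_\rho=\dot s_iv_\rho\pm zv_\rho$. Hence $h_k$ is $\pm z_kh_{k-1}$ plus a function of $z_1,\dots,z_{k-1}$. The Jacobian $\det(\partial\log h_k/\partial z_j)$ is therefore $\pm\prod_k h_{k-1}/h_k=\pm1/\Delta$.
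\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Since $c_{uv}^w>0$, the map $\varphi$ is dominant. So $\mathcal J\ne0$ by Proposition \ref{prop:phi}, and $\psi$ is dominant by Proposition \ref{prop:psi}. Together the two propositions give $\varphi^*\Omega\doteq\psi^*(f\mu_{\mathcal M})$. On the Marsh--Rietsch torus $f\mu_{\mathcal M}$ is a volume form, and every unit on a torus is a constant times a monomial. Hence
\[
\varphi^*\Omega=\kappa\,t^m\,\dlog t_1\wedge\dots\wedge\dlog t_N
\]
for some $\kappa\in\C^*$ and $m\in\Z^N$.

Let $\beta\in\R^N$ have $\Q$-linearly independent coordinates. The field $\C(Y)$ is finite over $\C(t)$, so the map $t_i\mapsto\tau^{\beta_i}$ extends to an embedding $\C(Y)\to\K$. Lemmas \ref{lem:dlog} and \ref{lem:Omega} give $m\cdot\beta\ge0$. The same holds for $-\beta$, so $m=0$.
\end{proof}

Let $g_1,\dots,g_N$ be coordinates identifying $U$ with affine space. Call a vector $\omega\in\R^N$ with $\Q$-linearly independent entries \textbf{admissible} if the monomial of least $\omega$-weight in $\Delta$ is $g_1g_2\cdots g_N$. The same condition on an anticanonical divisor appears in \cite{Knu}. Let $g^\omega\in U(\K)$ be the point with coordinates $\tau^{\omega_p}$.

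\begin{cor}\label{cor:indep}
Let $G$ be any semisimple group and let $\omega$ be admissible. Then $Y$ has exactly $c_{uv}^w$ $\K$-points over $g^\omega$. At each of them, $t_1,\dots,t_N$ are defined and independent.
\end{cor}

\begin{proof}
The coordinates of $g^\omega$ are algebraically independent. If $c_{uv}^w=0$, the fiber is therefore empty. Otherwise its points are the $c_{uv}^w$ extensions of the embedding $\C(U)\to\K$ to $\C(Y)$. By Theorem \ref{thm:volume},
\[
\dlog t_1\wedge\dots\wedge\dlog t_N\doteq\frac{g_1\cdots g_N}{\Delta(g)}\,\dlog g_1\wedge\dots\wedge\dlog g_N .
\]
The coefficient has valuation $0$ by admissibility, so Lemma \ref{lem:dlog} applies.
\end{proof}

\section{Proof of Theorems 1A and 1B}\label{sec:proof}

Both theorems follow from a statement about an arbitrary semisimple group. Define $a(q),a'(q)$ as in \S\ref{ssec:rule}, and put $S_w=U\cap\dot wU\dot w^{-1}$. The elements of $U$ that carry $a'wB$ to $awB$ form the coset
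\[
\Lambda(q)=a\,S_w\,a'^{-1},
\]
of dimension $d=N-\ell$.

\begin{thmC}
Let $g_1,\dots,g_N$ be coordinates on $U$ with an admissible weight $\omega$. Suppose that, over the field $\C(q)$, the coset $\Lambda(q)$ is an affine subspace in these coordinates. Let $L(q)$ be a $(d+1)\times(N+1)$ matrix of Laurent polynomials whose rows span the vectors $(1,g)$ for $g\in\Lambda(q)$, and use it to define labels and weights. Then $c_{uv}^w=\sum_b\wt(b)$, summed over all labels.
\end{thmC}

Let $b\in\R^\ell$ have $\Q$-linearly independent coordinates, and extend $\val_b$ to a valuation of $\C(q)$. Choose one set $J$ minimizing $\val_b(D_J)-\sum_{p\in J}\omega_p$. Row reduce $L(q)$ to a matrix $(r_{jp})_{j\in J,\,0\le p\le N}$ that is the identity on the columns $J$. There are $\ell$ indices $p\notin J$, and for these $r_{jp}=\pm D_{J-j+p}/D_J$. The equations of $\Lambda(q)$ are
\begin{equation}\label{eq:linear}
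g_p=\sum_{j\in J}r_{jp}(q)\,g_j\qquad(p\notin J),
\end{equation}
and minimality of $J$ gives
\begin{equation}\label{eq:ineq}
\val_b(r_{jp})+\omega_j\ge\omega_p .
\end{equation}

\begin{lem}\label{lem:shape}
The point $b$ is a label if and only if, for each $p\notin J$, equality holds in \eqref{eq:ineq} for some $j\in J$. In that case $j=j(p)$ is unique, and
\[
\omega_p-\omega_{j(p)}=E_p\cdot b\qquad(p\notin J)
\]
for the rows $E_p$ of a nonsingular integer matrix $E$. Moreover $\wt(b)=|\det E|$, and the number of labels is finite.
\end{lem}

\begin{proof}
By \eqref{eq:ineq}, the matrix $\bigl(\tau^{\omega_j-\omega_p}r_{jp}(\tau^b)\bigr)$ has entries in the valuation ring of $\K$. The minimizing sets are exactly the column bases of its reduction to $\C$. These cover all columns if and only if no column reduces to zero. This proves the first claim.

Suppose $b$ is a label. Make a graph on $\{0,\dots,N\}$ by joining $j\in J$ to $p\notin J$ whenever equality holds. Every component meets $J$, so the number $e$ of components is at most $d+1$. The differences $\omega_p-\omega_j$ along the edges span a $\Q$-vector space of dimension $N+1-e\ge\ell$. But they are values of $\val_b$, so they lie in the $\ell$-dimensional span of $b_1,\dots,b_\ell$. Hence $e=d+1$, each component contains exactly one element of $J$, and $j(p)$ is unique.

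Write $\val_b(r_{j(p)p})=E_p\cdot b$ with $E_p\in\Z^\ell$. The $\ell$ numbers $\omega_p-\omega_{j(p)}$ are linearly independent, so $E$ is nonsingular. Thus $b$ is determined by $J$, the function $j(\cdot)$ and $E$. Each $E_p$ is a difference of exponents occurring in two minors of $L(q)$, so there are finitely many possibilities.

Finally, fix $j_0\in J$. The numbers $\omega_j-\omega_{j_0}$, for $j\in J\setminus\{j_0\}$, together with the $\omega_p-\omega_{j(p)}$, form a basis of $\Gamma$. The same numbers $\omega_j-\omega_{j_0}$, together with the $b_i$, are $N$ generators of $\Gamma+\sum_i\Z b_i$, and so form a basis of it. The index is therefore $|\det E|$.
\end{proof}

\begin{proof}[Proof of Theorem 1C]
By Corollary \ref{cor:indep}, $c_{uv}^w$ is the number of $q\in(\K^*)^\ell$ with $g^\omega\in\Lambda(q)$, and each such $q$ is independent. Put $b=\val q$. Independence implies $\val r(q)=\val_b(r)$ for every rational function $r$. In \eqref{eq:linear} the left side has valuation $\omega_p$, so equality holds in \eqref{eq:ineq} for some $j$. By Lemma \ref{lem:shape}, $b$ is a label.

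Conversely, fix a label $b$. We count the solutions with $\val q=b$. Write $q_i=\tau^{b_i}z_i$, where the $z_i$ are units of the valuation ring. Any such $q$ is independent, so $D_J(q)\neq0$, and $g^\omega\in\Lambda(q)$ is equivalent to \eqref{eq:linear}.

Multiply the $p$th equation by $D_J(q)$, and divide it by $\tau^{\omega_p}$ times the lowest term of $D_J(q)$. The result is a Laurent polynomial equation in $z$ with coefficients in the valuation ring. By Lemma \ref{lem:shape}, it reduces modulo the maximal ideal to
\[
1=\kappa_p\,z^{E_p},\qquad\kappa_p\in\C^* .
\]
These $\ell$ binomial equations have $|\det E|$ solutions in $(\C^*)^\ell$, all simple. By Hensel's lemma, each lifts to exactly one solution over $\K$. So exactly $\wt(b)$ solutions have valuation $b$.
\end{proof}

It remains to check the two hypotheses of Theorem 1C for the coordinates $(Q,A)$ of \S\ref{ssec:rule}.

\begin{lem}\label{lem:admissible}
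The weights \eqref{eq:weights} are admissible.
\end{lem}

\begin{proof}
Write $[j]=\{1,\dots,j\}$, and let $\varepsilon_a$ be the weight of $e_a$. In both types $\rho=\sum_{j=1}^{n'}(\varepsilon_1+\dots+\varepsilon_j)$. So $\Delta\doteq\Delta_1\cdots\Delta_{n'}$, where $\Delta_j$ is the coefficient of $e_1\wedge\dots\wedge e_j$ in $g(f_1\wedge\dots\wedge f_j)$. By the Cauchy--Binet formula and Jacobi's identity for minors of the inverse,
\[
\Delta_j=\det(QA^{-T})_{[j],[j]}=\sum_{|I|=j}\pm\det Q_{[j],I}\,\det A_{I^c,[j]^c}.
\]

First use the unperturbed weights $(c-a)^2$ and $(c-a)^2-n^3(c-a)$. In any term of this expansion, the squares contribute between $0$ and $n(n-1)^2<n^3$. The linear parts contribute $-n^3\bigl(\sum_{c\notin[j]}c-\sum_{a\notin I}a\bigr)$. So a term of least weight has $I^c=[n-j]$. For this $I$, the sum of squares in each determinant is uniquely minimized by the order-preserving matching. The lowest monomial is therefore
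\[
\prod_{a=1}^{n-j}A_{a,a+j}\ \prod_{a=1}^{j}Q_{a,a+n-j}.
\]
In the skew case $j<n$, so no diagonal entry of $Q$ occurs in it. Every other term has weight larger by at least $1$ and involves at most $n$ variables. The perturbation in \eqref{eq:weights} thus leaves the lowest monomial unchanged. As $j$ runs from $1$ to $n'$, each coordinate occurs exactly once.
\end{proof}

\begin{lem}\label{lem:linear}
If $w$ is sorted, then $\Lambda(q)$ is the image of the affine map \eqref{eq:affine}.
\end{lem}

\begin{proof}
Let $h=w\cdot(n,\dots,2,1)$. If $G=SO_{2n}$ and $w(n)<0$, use $h=w\cdot(n,\dots,2,-1)$ instead. In each case $w^{-1}h$ is regular dominant, so the roots of $S_w$ are the positive roots that are positive on $h$. Thus $\fa$ is supported on the positions $a<c$ with $h_a>h_c$, and $\fq$ on the positions with $h_a+h_c>0$. The space $\fa$ is closed under multiplication, so
\[
S_w=\{(\eta,1+\xi):\ \eta\in\fq,\ \xi\in\fa\}.
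\]
The group law is $(Q,A)(Q',A')=(Q+AQ'A^T,AA')$. Hence
\[
a\,(\eta,1+\xi)\,a'^{-1}=\Bigl(M+X\bigl(M'+\eta+\xi M'+M'\xi^T+\xi M'\xi^T\bigr)X^T,\ X(1+\xi)X'\Bigr).
\]

Because $w$ is sorted, the negative entries of $h$ increase from left to right. So $a<c$ and $h_a>h_c$ together force $h_a>0$, and every nonzero row $a$ of $\xi$ has $h_a>0$. The matrix $\xi M'\xi^T$ is therefore supported on positions with $h_a,h_c>0$. It has the same symmetry as $M'$, so it lies in $\fq$. Replacing $\eta$ by $\eta-\xi M'\xi^T$ removes the quadratic term and gives \eqref{eq:affine}.
\end{proof}

\begin{proof}[Proof of Theorem 1B]
Combine Theorem 1C with Lemmas \ref{lem:admissible} and \ref{lem:linear}.
\end{proof}

\begin{proof}[Proof of Theorem 1A]
Pullback to $G/B$ identifies the structure constants of $G/P$ with those of the minimal coset representatives. We have $\ell(\lambda z)=\ell(\lambda)+\ell(z)$ and $\ell(\nu z)=\ell(\nu)+\ell(z)$, so $\lambda z\le\nu z$ and $\mu\le\nu z$. Theorem 1B therefore computes $c_{\lambda z,\mu}^{\nu z}$.

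Let $\partial$ be the divided difference operator that sends $\sigma_{xz}$ to $\sigma_x$ when $\ell(xz)=\ell(x)+\ell(z)$, and kills the other Schubert classes \cite{BGG}. Since $z\in W_P$, it commutes with multiplication by the $W_P$-invariant class $\sigma_\mu$. Hence $\partial(\sigma_{\lambda z}\sigma_\mu)=\sigma_\lambda\sigma_\mu$. Comparing coefficients of $\sigma_\nu$ gives $c_{\lambda z,\mu}^{\nu z}=c_{\lambda\mu}^\nu$.
\end{proof}

\end{document}
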